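\documentclass[10pt]{amsart}
\usepackage{amsfonts,amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\cO}{\mathcal{O}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\IQ}{\mathbb{Q}}
\newcommand{\IZ}{\mathbb{Z}}
\newcommand{\IA}{\mathbb{A}}
\newcommand{\IP}{\mathbb{P}}
\newcommand{\IF}{\mathbb{F}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fD}{\mathfrak{D}}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Sp}{Sp}
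\DeclareMathOperator{\GSp}{GSp}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[$2$-power torsion in class groups]{The $2$-power torsion in class groups of quartic extensions of a number field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F$ be an arbitrary number field and let $\ell$ be a power of $2$. We prove unconditionally that the conjectured bound $\#Cl_K[\ell]\ll D_K^{\ep}$ holds for almost all quartic extensions $K$ of $F$, with a power saving in the number of exceptions. For these $\ell$ this gives the optimal exponent in the quartic case of a theorem of Widmer. It does the same, without GRH, for his theorem on fields containing a given field. For general $\ell$ it allows one to replace $\ell$ by its odd part.
\end{abstract}

\maketitle

\section{Introduction}

The subject of this article is the $\ell$-torsion subgroup $Cl_K[\ell]$ of the class group, as $K$ runs through the quartic extensions of a fixed number field $F$. When $\ell$ is a power of $2$ we obtain the conjectured upper bound outside a set of density zero. No hypothesis on $F$ or on the Galois group is needed.

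Let $m=[F:\IQ]$, let $D_K$ be the absolute value of the discriminant of $K$ over $\IQ$, and let $X\geq 2$. Implied constants may depend on $F$ and on the arbitrarily small number $\ep>0$. The letters $C$ and $c$ stand for large and small positive constants which depend only on $F$, and which may change from line to line.

For $K$ of degree $d$ the class number gives $\#Cl_K[\ell]\ll_d D_K^{1/2+\ep}$, whereas one expects
\begin{equation}\label{conj}
\#Cl_K[\ell]\ll_{d,\ell} D_K^{\ep}.
\end{equation}
Under GRH, Ellenberg and Venkatesh \cite{EV} lowered the exponent $1/2$ by $1/(2\ell(d-1))$. Ellenberg, Pierce and Wood \cite{EPW} obtained unconditional savings for almost all fields of degree at most $5$. Widmer \cite[Theorem 1.3]{Wi} strengthened these as follows, where $\delta_0(4)=1/48$ and $\delta_0(5)=1/200$.

\begin{theorem}[Widmer]\label{ThmW}
Let $d\in\{4,5\}$ and $0<\gamma\leq 1/(d+1)$, and put $\delta=\min\{\gamma/\ell,\delta_0(d)\}$. Among the non-$D_4$ fields of degree $d$ with $D_K\leq X$, the estimate
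$$\#Cl_K[\ell]\ll_{\ell,\gamma}D_K^{1/2-\delta+\ep}$$
has $O_{\ell,\gamma}(X^{1-\delta+\ep}+X^{\gamma(d+1)})$ exceptions.
\end{theorem}

Assuming GRH he also treated fields containing $F$, and for $100\%$ of the quartic extensions of $F$ he reached the exponent $1/2-1/(5\ell)$ \cite[Corollary 1.8]{Wi}. The method was refined by Frei and Widmer \cite{FW}, by Koymans and Thorner \cite{KT}, and by Lemke Oliver and Smith \cite{LOS}. For primitive quartic extensions of $F$ the outcome is the unconditional estimate
\begin{equation}\label{KT}
\sum_{D_K\leq X}\#Cl_K[\ell]\ll_\ell X^{3/2-1/(3\ell+1)+\ep}.
\end{equation}
Frei, Sofos and Widmer \cite{FSW} use a quasi-Riemann hypothesis to obtain pointwise bounds, and to extend such estimates to arbitrary families. For $\ell=2$, Bhargava, Shankar, Taniguchi, Thorne, Tsimerman and Zhao \cite{BSTTTZ} proved the pointwise exponent $1/2-1/(2d)$, and $0.2784\ldots$ for $d\in\{3,4\}$. Here is our main result.

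\begin{theorem}\label{Thm1}
For every number field $F$ there is $c>0$ with the following property. Let $\ell=2^a$ with $a\geq1$, and let $0<\gamma\leq1$. Then
$$\#Cl_K[\ell]\leq D_K^{\gamma}$$
for all but $O(X^{1-c\gamma/a+\ep})$ quartic extensions $K/F$ with $D_K\leq X$.
\end{theorem}

There are $\asymp X$ quartic extensions with $D_K\leq X$, and the same is true of those with group $S_4$ \cite{Bh05,BSW}. Thus we have the following.

\begin{corollary}\label{Cor1}
If $\ell$ is a power of $2$ and $\ep>0$, then \eqref{conj} holds for $100\%$ of the fields of degree $4m$ containing $F$, and for $100\%$ of the $S_4$-quartic extensions of $F$.
\end{corollary}

Since $\#Cl_K[\ell]$ is multiplicative in $\ell$, Theorem \ref{Thm1} combines with \eqref{KT} to give an improvement for every even $\ell$.

\begin{corollary}\label{Cor2}
Let $\ell'$ be the odd part of $\ell$. There is $\delta=\delta(F,\ell,\ep)>0$ such that
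$$\#Cl_K[\ell]\ll_\ell D_K^{1/2-1/(3\ell'+1)+\ep}$$
for all but $O_\ell(X^{1-\delta})$ primitive quartic extensions $K/F$ with $D_K\leq X$.
\end{corollary}

We obtain nothing new for odd $\ell$, or for quintic extensions. In those cases \eqref{conj} for almost all fields remains beyond our method.

Write $h(K)=\#Cl_K[2]$. As $\#Cl_K[2^a]\leq h(K)^a$, Theorem \ref{Thm1} follows from the second of the next two estimates by summing over dyadic ranges of $D_K$.

\begin{theorem}\label{Thm2}
For every number field $F$ there is $c\in(0,1)$ such that
$$\sum_{\substack{[E:F]=3\\ D_E\leq X}}h(E)^{1+c}\ll X^{1+\ep}\qquad\text{and}\qquad\sum_{\substack{[K:F]=4\\ D_K\leq X}}h(K)^{c}\ll X^{1+\ep}.$$
\end{theorem}

The first moment of $h(E)$ for cubic fields is due to Bhargava \cite{Bh05}. The work closest to ours is that of Bhargava, Shankar and Swaminathan, who bounded the second moment for $2$-Selmer groups of elliptic curves \cite{BSS1} and for monogenized cubic fields \cite{BSS2}. They encode square roots of the inverse different of a quartic ring by symmetric matrices, following Swaminathan. The Lagrangian subspaces below are a reformulation of that idea.

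The difficulty in ordering by discriminant is that a typical cubic extension has no generator of index much below $X^{1/4}$ (cf.\ \cite{BHS}). We therefore have to count Lagrangians of height $X^{1/4}$ under a congruence condition whose modulus $\fn$ has norm $X^{1/4}$ as well. We majorize this condition by a function whose Eisenstein series has conductor only $N\fn^2$. This function was suggested by the basic functions of Braverman and Kazhdan \cite{BK}. When $\fn$ has only small prime factors, we can alternate between the functional equation and discarding a small factor of $\fn$, in the spirit of Heath-Brown's proof of the quadratic large sieve \cite{HB}. Finally we show that such an $\fn$ is almost always available.

We use the following notation. For an algebraic number, vector or matrix $x$, let $\|x\|$ be the $m$-th power of the largest modulus of a conjugate of an entry. A coset of an ideal $\fa\neq0$ of $\cO_F$ has $O(1+T/N\fa)$ elements with $\|x\|\leq T$. Absolute values $|\cdot|_v$ satisfy the product formula, and heights are relative to $F$. There are $O(V^{j+1})$ points in $\IP^j(F)$ of height at most $V$. A point of height $V$ has \emph{reduced coordinates}: they are integral, they generate one of finitely many ideals, and their maximum is $\asymp V^{1/m}$ in each embedding.

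\section{The key lemma}\label{seckey}

Fix an $\cO_F$-lattice $W$ of rank $4$ with a non-degenerate symmetric bilinear form, such that the dual of $W$ is an ideal multiple of $W$. Fix a majorant of the form at each infinite place. The space $F^2\otimes W$ is symplectic. For a Lagrangian subspace $L$ let $x_L\in\bigwedge^4(F^2\otimes W)$ be a Pl\"ucker vector. We call $L$ \emph{null} if $L=F^2\otimes P$ for an isotropic plane $P$, and we use the same word over residue fields.

A symplectic basis gives the usual local norms $|x|^0_v$, Euclidean at infinity. A \emph{standard norm} is one of the form $|\nu(\gamma)|_v^2|\gamma^{-1}x|^0_v$, where $\gamma\in\GSp_8(F_v)$ has multiplier $\nu(\gamma)$. The lattice $\cO_F^2\otimes W$ and the majorants determine standard norms $|x|_v$.

Let $I_v(s)$ be the degenerate principal series of $\Sp_8(F_v)$. It consists of functions on the cone of Pl\"ucker vectors of Lagrangians with $\Phi_v(ax)=|a|_v^{-s}\Phi_v(x)$. For a holomorphic section $\Phi=\otimes\Phi_v$, the Siegel Eisenstein series $E(s,\Phi)=\sum_L\Phi(x_L)$ converges for $\re s>5$. We need three known facts. In \cite{KR,GQT} the variable is our $s-5/2$.

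\begin{itemize}
\item[(E1)] Put $\Delta(s)=\zeta_F(s)\zeta_F(2s-2)\zeta_F(2s-4)$, and let $G(s)\Delta(s)$ be the same product of completed zeta functions. If every $\Phi_v$ is the $(-s)$-th power of a standard norm, then $G(s)\Delta(s)E(s,\Phi)$ is meromorphic of finite order, and invariant under $s\mapsto5-s$ \cite{La,Mu}.
\item[(E2)] In $\re s\geq5/2$ the only singularities of $E(s,\Phi)$ are at most simple poles at $s=3,4,5$ \cite{KR}, \cite[\S6]{GQT}.
\item[(E3)] At $s=4$ and $s=5$ the residue is an equivariant map to automorphic forms. As a module for $\Sp_8(F_\fp)$, its image is a multiple of one irreducible spherical representation. For $s=4$ this is the one attached to the split binary quadratic space, and for $s=5$ it is the trivial one \cite[\S4]{KR}, \cite[\S6]{GQT}.
\end{itemize}

For $g\in\GL_2(\IA_F)$ and $0\neq u\in F^2$ set
$$H_g(L)=|\det g|^2\prod_v|g_v^{-1}x_L|_v,\qquad \lambda_g(u)=|\det g|^{1/2}\prod_v|g_v^{-1}u|_v .$$
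For a prime $\fp$ we write $q=N\fp$ and $t_\fp=\mathrm{diag}(1,\varpi_\fp)$. Let $k_\fp=k_\fp(g,L)$ be the dimension in which the reductions of $g_\fp^{-1}L$ and $(1,0)\otimes W$ meet, and put $j_\fp=|k_\fp-2|$. Then
$$H_{gt_\fp}(L)=q^{2-k_\fp}H_g(L).$$
Let $\fn$ be a squarefree ideal, and put $t_\fd=\prod_{\fp\mid\fd}t_\fp$ for $\fd\mid\fn$. Given $Y\geq2$, let $\cG_\fn$ be the set of $g\in\PGL_2(F)\backslash\PGL_2(\IA_F)$ with $\lambda_{gt_\fd}(u)\geq1/Y$ for all $u\neq0$ and all $\fd\mid\fn$. With $H^-(L)=\min_{\fd\mid\fn}H_{gt_\fd}(L)$ we define
$$\cZ_\fn(g,s)=\Delta(s)\sum_L H^-(L)^{-s}\prod_{\fp\mid\fn}\bigl(q^{-j_\fp s}+q^{2-2s}\bigr).$$
Finally, put $\gamma(s)=G(5-s)/G(s)$. This function is holomorphic in $\re s<3$ and grows polynomially in vertical strips. It vanishes at $s=1,2$, and to order at least $3$ at $s=0$.

\begin{lemma}\label{keylemma}
We have
\begin{equation}\label{FE}
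\cZ_\fn(g,s)=\gamma(s)N\fn^{5-2s}\cZ_\fn(g,5-s).
\end{equation}
The function $\cZ_\fn(g,s)$ is holomorphic except for at most simple poles at $3,4,5$, and grows polynomially in vertical strips. For $g\in\cG_\fn$ its residues at $4$ and $5$ are $O_W(2^{\omega(\fn)}Y^CN\fn^{-3})$.
\end{lemma}

\begin{proof}
We start with an identity at one prime $\fp\mid\fn$. We may take $g_\fp=1$, and scale the form so that $\Lambda=\cO_\fp^2\otimes W$ is self-dual. Put $\Lambda'=t_\fp\Lambda$ and $z=q^{-s}$, and write $|x|_\Lambda$ for the norm defined by a lattice $\Lambda$. For $x=x_L$ let
$$\phi=|x|_\Lambda^{-s},\qquad\phi'=(q^{-2}|x|_{\Lambda'})^{-s}=z^{2-k}\phi .$$
Let $\phi^-=\phi$ if $k\leq2$, and $\phi^-=\phi'$ otherwise. The local section in $\cZ_\fn$ is $\beta=(z^j+q^2z^2)\phi^-$.

Let $P\subset\Lambda'/\fp\Lambda$ be a subspace of dimension $i\in\{1,2\}$, and let $\Lambda_P\subset\Lambda$ be the preimage of $P^\perp$. Then $|x|_{\Lambda_P}=q^{i-\dim(P\cap\bar L)}|x|_\Lambda$, where $\bar L$ is the reduction of $L$. The self-dual lattices $\Lambda''\supset\Lambda_P$ correspond to the Lagrangians of the $2i$-dimensional space $\Lambda_P^\vee/\Lambda_P$. The subspace $L$ cuts out one such Lagrangian, and if $\Lambda''$ meets it in dimension $t$ then $|x|_{\Lambda''}=q^{-t}|x|_{\Lambda_P}$. The numbers of $\Lambda''$ with $t=0,\dots,i$ are $q,1$ for $i=1$, and $q^3,q^2+q,1$ for $i=2$. Hence
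$$\theta_i:=\sum_P\sum_{\Lambda''}|x|_{\Lambda''}^{-s}=\phi\,c_i\sum_Pz^{i-\dim(P\cap\bar L)},\qquad c_i=\prod_{a=1}^i(z^{-1}+q^a).$$
Define $\theta_1'$ in the same way from $\Lambda'\supset\fp\Lambda$. This replaces $(\phi,k)$ by $(\phi',4-k)$. Put $\Theta_0=\phi+\phi'$, $\Theta_1=\theta_1+\theta_1'$, $\Theta_2=\theta_2$, and $[a]=1+\dots+q^{a-1}$. Counting subspaces $P$ of a $4$-space according to their intersection with a $k$-space gives
$$\begin{array}{c|c|c|c}
j&\Theta_0/\phi^-&\Theta_1/(c_1\phi^-)&\Theta_2/(c_2\phi^-)\\\hline
0&2&2(1+q)(1+q^2z)&1+q(1+q)^2z+q^4z^2\\
1&1+z&1+(1+q)[3]z+q^3z^2&[3]z(1+q^2z)\\
2&1+z^2&[4]z(1+z)&(1+q^2)[3]z^2
\end{array}$$
Multiplying out in each row, we find
\begin{equation}\label{identity}
(q^s-q^2-q^3+q^{5-s})\,q^s\beta=\Theta_2-q(1+q)\Theta_1+q^2[4]\Theta_0 .
\end{equation}
The right side is a combination of $(-s)$-th powers of standard norms, with coefficients independent of $s$. The first factor on the left is invariant under $s\mapsto5-s$.

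Apply \eqref{identity} at all $\fp\mid\fn$. By (E1), $N\fn^sG(s)\cZ_\fn(g,s)$ has finite order and is invariant under $s\mapsto5-s$, which is \eqref{FE}. By (E2) its poles in $\re s\geq5/2$ are at most simple and lie in $\{5/2,3,4,5\}$. The symmetry excludes a simple pole at $5/2$, and \eqref{FE} shows that $\cZ_\fn$ has no pole in $\re s<5/2$. Polynomial growth follows from \eqref{FE} and the Phragm\'en--Lindel\"of principle.

It remains to bound the residues. Average the $(-s)$-th power of a standard norm over the stabilizer of a self-dual lattice $\Lambda_0$. The result is $|x|_{\Lambda_0}^{-s}$ times a zonal spherical function of $\GSp_8$, and the latter is invariant under $s\mapsto5-s$. The averages of $\Theta_0$ therefore have this symmetry, and by \eqref{identity} so do those of $q^s\beta$. Now $\beta=\Theta_0$ at $s=1$, and $\beta=\frac12(1+q^2)\Theta_0$ at $s=0$. Consequently
$$\beta-q^{-3}\Theta_0\in I_\fp(4)\qquad\text{and}\qquad\beta-\tfrac12(q^{-3}+q^{-5})\Theta_0\in I_\fp(5)$$
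have average zero for every $\Lambda_0$. They generate submodules without spherical vectors, and by (E3) the residue map kills them. So at $s=4$ and $s=5$
$$|\mathrm{Res}\,\cZ_\fn(g,s)|\leq N\fn^{-3}\sum_{\fd\mid\fn}|\mathrm{Res}\,\cZ_{(1)}(gt_\fd,s)|.$$
Automorphic forms have moderate growth, so each term is $O_W(Y^C)$.
\end{proof}

\section{The main proposition}

We give $\PGL_2(F)\backslash\PGL_2(\IA_F)$ its invariant probability measure. In this section implied constants may also depend on $W$ and $R$, but the exponents $C$ do not.

\begin{proposition}\label{mainprop}
Let $R\geq1$, and let $\fn$ be squarefree with $n=N\fn\leq Y^R$. Suppose that all prime factors of $\fn$ have norm at most $Y$. Then for all $H>0$
$$\int_{\cG_\fn}\#\{L\text{ not null};\ H_{gt_\fd}(L)\leq H\text{ for all }\fd\mid\fn\}\,dg\ll Y^C\Bigl(\frac{H^5}{n^3}+\frac{H^3}{n}\Bigr).$$
\end{proposition}

\begin{proof}
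For $\fm\mid\fn$ write $M=N\fm$ and $\rho_M(H)=H^5/M^3+H^3/M$. Put
$$P_\fm(H)=\int_{\cG_\fm}\#\{L\text{ not null};\ H_g(L)\leq H,\ j_\fp=0\text{ for all }\fp\mid\fm\}\,dg,$$
and let $\mu(N)$ be the supremum of $P_\fm(H)/\rho_M(H)$ over $H>0$ and $\fm\mid\fn$ with $M\leq N$.

By reduction theory, each element of $\cG_{(1)}$ has a representative $g$ whose finite part lies in a fixed compact set, and such that $g_v^{\pm1}$ has entries $O(Y^C)$ for $v\mid\infty$. We use such representatives. There are $O(H^5)$ Lagrangians with $H_1(L)\leq H$ \cite{FMT}. Hence
\begin{equation}\label{trivial}
\mu(N)\ll Y^CN^3 .
\end{equation}

\emph{Step 1.} Write $\cZ_\fm(g,s)=\cZ^0(s)+\sum_\nu a_\nu(g)\nu^{-s}$, where $\cZ^0$ is the contribution of the null $L$. The $a_\nu$ are non-negative. We claim that
\begin{equation}\label{step1}
\int_{\cG_\fm}\sum_{\nu\leq H}a_\nu(g)\,dg\ll\mu(M)\rho_M(H).
\end{equation}
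Prescribe the $j_\fp$, and let $\fm_0$ be the product of the $\fp\mid\fm$ with $j_\fp=0$. Right translation by $\left(\begin{smallmatrix}0&1\\ \varpi_\fp&0\end{smallmatrix}\right)$ preserves $\cG_\fm$ and $H^-$, and replaces $k_\fp$ by $4-k_\fp$. If all $k_\fp\leq2$ then $H^-=H_g$. So the integrated number of non-null $L$ with these $j_\fp$ and with $H^-(L)\leq H$ is at most $2^{\omega(\fm/\fm_0)}P_{\fm_0}(H)$. The left side of \eqref{step1} is therefore at most
$$\mu(M)\sum_{\sigma\in\{3,5\}}\frac{H^\sigma}{M^{\sigma-2}}\Delta(\sigma)\prod_{\fp\mid\fm}\Bigl(1+q^{2-2\sigma}+2q^{\sigma-2}\sum_{j=1,2}(q^{-j\sigma}+q^{2-2\sigma})\Bigr).$$
Each factor is $1+O(q^{-2})$, which proves \eqref{step1}. Since $\max_{\fd\mid\fn}H_{gt_\fd}=H^-\prod q^{j_\fp}$, the proposition will follow from \eqref{step1} once we show that $\mu(n)\ll Y^C$.

\emph{Step 2.} We claim that
\begin{equation}\label{step2}
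P_\fm(H)\ll Y^CH^5/M^3+\mu(M)H^3/M .
\end{equation}
This is clear for $H<M$, so let $H\geq M$. Consider
$$S(H)=\int_{\cG_\fm}\sum_\nu a_\nu e^{-\nu/H}dg=\int_{\cG_\fm}\frac1{2\pi i}\int_{(6)}\Gamma(s)\bigl(\cZ_\fm(g,s)-\cZ^0(s)\bigr)H^s\,ds\,dg .$$
Below, a \emph{secondary term} is a linear combination of $H^3$ and $H^{5/2}$ with coefficients independent of $H$.

For null $L$ all $j_\fp$ vanish and $H_g(L)$ does not depend on $g$. The isotropic planes lie on two conics, so $\sum_{L\text{ null}}H_g(L)^{-s}$ converges for $\re s>1/2$. Thus, in $\re s\geq2$, the function $\cZ^0$ has at most a simple pole at $5/2$ and has polynomial growth, uniformly in $\fm$. Moving the contour to $\re s=2$, we see that it contributes a secondary term and $O(H^2)$.

For $\cZ_\fm$ we move to $\re s=-1/2$. There is no pole at $0$, because $\cZ_\fm(g,0)=0$ by \eqref{FE}. By Lemma \ref{keylemma} the residues give a secondary term and $O(Y^CH^5/M^3)$. In the remaining integral we insert \eqref{FE}. The part involving $\cZ^0(5-s)$ is moved to $\re s=3-1/(4R)$. It gives a secondary term and $O(YH^5/M^3)$. The other part equals
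$$M^5\int_{\cG_\fm}\sum_\nu a_\nu\nu^{-5}w(\nu H/M^2)\,dg,\qquad w(x)=\frac1{2\pi i}\int_{(-1/2)}\Gamma(s)\gamma(s)x^sds .$$
As $\Gamma\gamma$ is holomorphic in $-1<\re s<3$, we have $w(x)\ll\min\{x^{-1/2},x^{5/2}\}$. By \eqref{step1} and dyadic summation, this part is
$$\ll\mu(M)M^5\bigl(M^{-3}+M^{-1}(H/M^2)^2\bigr)\ll\mu(M)H^3/M .$$
Altogether $S(H)=aH^3+a'H^{5/2}+O(Y^CH^5/M^3+\mu(M)H^3/M)$. By \eqref{step1}, both $S(M)$ and $S(4M)$ are $O(\mu(M)M^2)$. Solving for $a$ and $a'$ shows that $aM^3$ and $a'M^{5/2}$ are $O((Y^C+\mu(M))M^2)$. Since $P_\fm(H)\leq eS(H)$, we obtain \eqref{step2}.

In particular there is $C_0=C_0(F,W,R)$ such that
\begin{equation}\label{largeH}
P_\fm(H)/\rho_M(H)\leq\tfrac12\mu(M)+O(Y^C)\qquad(H\geq C_0M).
\end{equation}

\emph{Step 3.} Now let $H<C_0M$ and $M>Y$. For a pair $(g,L)$ counted by $P_\fm(H)$, let $\fa$ be the product of those $\fp\mid\fm$ at which $g_\fp^{-1}L$ has null reduction.

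Suppose first that $N\fa\leq M/Y$. Choose $\fm'$ with $\fa\mid\fm'\mid\fm$ and $M/Y^2<N\fm'\leq M/Y$. Over any field, a Lagrangian which meets $u\otimes W$ in dimension $2$ for three points $u\in\IP^1$ is null. Indeed, it equals $u_1\otimes P_1\oplus u_2\otimes P_2$, and it meets $u_3\otimes W$ in $u_3\otimes(P_1\cap P_2)$. Now average over right translations by $\GL_2(\cO_\fp)$ for $\fp\mid\fm/\fm'$. These preserve $\fa$ and all the conditions defining $P_{\fm'}(H)$, and $j_\fp=0$ holds with probability at most $2/q$. By \eqref{step2} these pairs contribute at most
$$\sum_{\fm'}2^{\omega(\fn)}\frac{N\fm'}{M}P_{\fm'}(H)\ll4^{\omega(\fn)}\bigl(Y^C+\mu(M/Y)\bigr)\rho_M(H).$$

Suppose next that $N\fa>M/Y$. Take $x=x_L$ in reduced coordinates, so that $\|x\|\ll Y^CH$. We remove from $\fa$ the primes in a fixed finite set, after which $x$ reduces at each $\fp\mid\fa$ to the Pl\"ucker vector of a null subspace. Thus $x$ is fixed by $\SL_2(\IZ)$ modulo $\fa$. Since $L$ is not null, one of the two elementary generators of $\SL_2(\IZ)$ moves $x$. Hence $N\fa\ll Y^CH$, and so $H\gg MY^{-C}$. On the other hand, $x$ lies in one of at most $2q^2$ classes modulo each $\fp\mid\fa$. A class modulo $\fa$ contains $O((1+Y^CH/N\fa)^{70})=O(Y^C)$ such vectors. These pairs therefore contribute
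$$\ll4^{\omega(\fn)}Y^CM^2\ll4^{\omega(\fn)}Y^CH^3/M .$$

Together with \eqref{largeH}, and with \eqref{trivial} for $M\leq Y$, this shows that
$$\mu(N)\ll4^{\omega(\fn)}\bigl(Y^C+\mu(N/Y)\bigr)\qquad(N>Y).$$
We iterate at most $R$ times and finish with \eqref{trivial}. As $4^{R\omega(\fn)}\ll n^{1/R}\leq Y$, we get $\mu(n)\ll Y^C$.
\end{proof}

\section{Proofs of the Theorems}

\subsection{Smooth determinants}

\begin{lemma}\label{smooth}
There are $C_1,\eta_0>0$, depending only on $F$, with the following property. Let $\eta>0$ and $T^\eta\leq Z\leq T^{\eta_0}$. For all but $O_\eta(T^{12}/Z)$ pairs of symmetric $3\times3$ matrices over $\cO_F$ with $\|A\|,\|B\|\leq T$, there is a positive integer $j\leq Z^2$ such that $\det(A+jB)$ is non-zero and exactly divisible by a squarefree ideal $\fn$, where $N\fn\geq T^3Z^{-C_1}$ and all prime factors of $\fn$ have norm in $(Z,Z^{C_1}]$.
\end{lemma}

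\begin{proof}
Let $y=Z^{C_2}$, where $C_2$ is chosen at the end. The exponents $C,c$ below do not depend on $C_2$, and $\eta_0$ is chosen after $C_2$. Take $k$ with $T^3y^{-2}<y^k\leq T^3y^{-1}$, and let $\mathcal N$ be the set of products of $k$ distinct primes with norms in $(y,2y]$. Then $\rho=\sum_{\fn\in\mathcal N}N\fn^{-1}$ satisfies $(\log T)^{-k}\ll\rho\ll1$. Choose $T_1\ll TZ^{2m}$ so that $\|A+jB\|\leq T_1$ and $\|\det(A+jB)\|\leq T_1^3$ always hold. For $a\in\cO_F$ put
$$f(a)=\#\{\fn\in\mathcal N;\ \fn\mid a\}-\rho\quad\text{if }0<\|a\|\leq T_1^3,$$
and $f(a)=0$ otherwise. Then $f\ll_\eta1$. We shall show that for $j\neq j'$
\begin{equation}\label{corr}
\sum_{A,B}f(\det(A+jB))f(\det(A+j'B))\ll T^{12}Z^Cy^{-c}.
\end{equation}
For large $C_2$ this gives $\sum_{A,B}|\sum_jf(\det(A+jB))|^2\ll T^{12}Z^2$. Only $O(Z^2T^{11})$ pairs have a vanishing determinant. By Chebyshev's inequality, all but $O(T^{12}/Z)$ pairs have a non-zero $\det(A+jB)$ divisible by some $\fn\in\mathcal N$. The cofactor has norm $O(Z^Cy^2)$, and removing its prime factors from $\fn$ proves the lemma.

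To prove \eqref{corr}, put $l=j-j'$ and fix $A+j'B$, with top left entry $a_0$. The top left entry $b$ of $B$ then runs over the integers in a fixed convex set. The other entries of $B$ correspond injectively to the lower $2\times2$ block $Q$ of $A+jB$ and the rest $v$ of its first row. With $D=\det Q$ and $Q^*$ the adjugate form, it suffices to show that
\begin{equation}\label{Qv}
\sum_{\|Q\|,\|v\|\leq T_1}\Bigl|\sum_bf\bigl(D(a_0+lb)-Q^*(v)\bigr)\Bigr|\ll T^6Z^Cy^{-c}.
\end{equation}

Let $e(x)=\exp(2\pi i\Tr_{F/\IQ}x)$. By Parseval's identity on the torus dual to $\cO_F$,
$$\mathcal S:=\sum_{\|D\|\ll T_1^2}\sum_{a\in\cO_F}\Bigl|\sum_bf(a+lDb)\Bigr|^2=\int|\hat f(\alpha)|^2\sum_D\Bigl|\sum_be(\alpha lDb)\Bigr|^2d\alpha .$$
Let $P$ be a small power of $y$. Those $\alpha$ for which the sum over $D$ is at most $T_1^4/P$ contribute $O(T_1^7/P)$. For any other $\alpha$, summing over $b$ along cosets of $\IZ$ shows that $\Tr(\alpha lD)$ is within $O(PT_1^{-1/m})$ of an integer for a proportion $\gg1/P$ of the $D$. Apply Vinogradov's lemma on small fractional parts to differences of such $D$, along each vector of an integral basis. We get $\alpha=\alpha_0+\alpha_1$, where $\alpha_0$ has order $r\ll(PZ)^C$ and $\alpha_1$ has coordinates $O((PZ)^CT^{-3/m})$. These $\alpha$ have measure $O((PZ)^CT^{-3})$.

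Each $\fn\in\mathcal N$ is coprime to $r$, so it is equidistributed modulo $r$. Also $r\fn$ has a fundamental cell of diameter $O(r(T^3/y)^{1/m})$. Splitting the range $\|a\|\leq T_1^3$ into such cells gives
$$\sum_{a\in\fn}e(\alpha a)-\frac1{N\fn}\sum_{a\in\cO_F}e(\alpha a)\ll\frac{T^3}{N\fn}(PZ)^Cy^{-1/m}.$$
Hence $\hat f(\alpha)\ll T^3(PZ)^Cy^{-1/m}$ for these $\alpha$, and so $\mathcal S\ll T^7Z^Cy^{-c}$.

Next let $P$ be a still smaller power of $y$, and put $R=Q^*(v)$. Discard $(Q,v)$ if some conjugate of $R$ has modulus below $T_1^{3/m}/P$, or if an ideal $\mathfrak e$ of norm above $P$ satisfies $\mathfrak e\mid v$ or $\mathfrak e^2\mid D$. Each value of $D$ comes from $O(T_1^{1+\ep})$ matrices $Q$, so we lose a proportion $O(T^\ep P^{-c})$.

We claim that each $(D,R)$ comes from $O(T^\ep P^C)$ remaining pairs. A pair is determined by the unique $\gamma\in\SL_2(F)$ which has first column $v$ and transforms $Q^*$ into $\mathrm{diag}(R,D/R)$. At a prime $\fp$ with $\fp^e\,\|\,v$, complete $\varpi^{-e}v$ to a basis of $\cO_\fp^2$ of determinant $1$. The off-diagonal entry of $Q^*$ is then a square root of $-D$ modulo $\varpi^{-2e}R$. This root and $e$ determine $\gamma^{-1}\cO_\fp^2$. So there are $O(T^\ep P^2)$ possible lattices $\gamma^{-1}\cO_F^2$. The two columns of $\gamma$ have conjugates $O(T_1^{1/m})$ and $O(PT_1^{-1/m})$. Thus, if $\gamma$ and $\gamma'$ give the same lattice, then $\gamma'\gamma^{-1}$ is integral with conjugates $O(P)$. This proves the claim.

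By Cauchy's inequality, the left side of \eqref{Qv} is
$$\ll T_1^{6+\ep}P^{-c}+(T_1^{5+\ep}P^C\mathcal S)^{1/2}\ll T^6Z^Cy^{-c}.\qedhere$$
\end{proof}

\subsection{Typical cubic extensions}\label{typical}

Until Section \ref{cubic}, $E$ denotes a non-Galois cubic extension of $F$ with $D_E\leq X$. Traces and norms of elements are taken from $E$ to $F$, and $\fD$ is the relative different. Put $T=X^{1/12}$ and $Z=X^\eta$, with $\eta>0$ small. Implied constants may depend on $\eta$, and $X$ is large.

Let $\Sel(E)$ be the group of $\delta\in E^\times/E^{\times2}$ which have square norm and generate the square of an ideal $\fa$. As $[E:F]$ is odd, $\#\Sel(E)\asymp h(E)$. Let $\tau_1,\tau_2$ span a submodule of bounded index in the trace zero part of $\fD^{-1}$, and let $x_1,x_2,x_3$ span a submodule of bounded index in $\fa$. As in Bhargava's parametrization \cite{Bh04}, we form the integral matrices
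$$A=(\Tr(\tau_1x_ix_j/\delta)),\qquad B=(\Tr(\tau_2x_ix_j/\delta)).$$
Their four common zeros in $\IP(E\otimes\bar F)$ are the square roots of $\delta$, up to sign. None of them is rational unless $\delta=1$. The pair $(A,B)$ determines $(E,\delta)$ up to isomorphism, since a singular member of the pencil is defined over $E$ and splits over $E(\sqrt\delta)$. Moreover
\begin{equation}\label{detA}
(\det A)=\mathfrak c^2N_{E/F}(\tau_1\fD)\neq0,\qquad N\mathfrak c\ll1 .
\end{equation}

By Minkowski's second theorem we can choose these bases with
$$\|\tau_1\|\asymp D_E^{-1/4}t^{-1},\qquad\|\tau_2\|\asymp D_E^{-1/4}t,\qquad\|x_i/\sqrt\delta\|\asymp D_E^{1/6}s_i,$$
where $t\geq1$, $s_1\leq s_2\leq s_3$ and $s_1s_2s_3=1$. Call $(E,\delta)$ \emph{balanced} if $D_E\geq X/Z$ and $t,s_3\leq Z$. The next lemma is a crude form of the cusp estimate in \cite{Bh05}.

\begin{lemma}\label{cusp}
There are $O(X^{1+\ep})$ pairs $(E,\delta)$ with $\delta\neq1$, and all but $O(X^{1+\ep}/Z)$ of them are balanced.
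\end{lemma}

\begin{proof}
Restrict $\lambda=D_E^{1/12}$, $t$ and the $s_i$ to dyadic ranges. Then $(A,B)$ lies in the box $\|a_{ij}\|\ll\lambda s_is_j/t$, $\|b_{ij}\|\ll\lambda s_is_jt$. Unipotent changes of the two bases give $\gg t^2(s_3/s_1)^2$ distinct pairs in this box for each $(E,\delta)$.

We have $\det A\neq0$ and $(a_{11},b_{11})\neq(0,0)$. So the sides belonging to $a_{13}$, $a_{22}$ and $b_{11}$ are $\gg1$. Hence only the sides of $a_{11}$ and $a_{12}$ can be small, and there are $O(X^\ep)$ dyadic ranges. The number of $(E,\delta)$ in one range is
$$\ll\frac{\lambda^{12}s_1^2}{t^2s_3^2}\Bigl(1+\frac t{\lambda s_1^2}+\frac{t^2}{\lambda^2s_1^3s_2}\Bigr)\ll\frac{\lambda^{12}}{t^2s_3^2}+\lambda^{11}.\qedhere$$
\end{proof}

Let $Y=Z^{C_3}$, with $C_3$ large in terms of $F$. Call $E$ \emph{admissible} if $D_E\geq X/Y$, and if one can choose $\tau_1,\tau_2$ and a squarefree ideal $\fn$ such that
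\begin{itemize}
\item $\|\tau_1\|,\|\tau_2\|\leq X^{-1/4}Y$;
\item $\fn$ exactly divides $N_{E/F}(\tau_1\fD)$, and $N\fn\geq X^{1/4}/Y$;
\item all prime factors of $\fn$ have norm in $(Z,Y]$.
\end{itemize}
Balanced pairs have $\|A\|,\|B\|\ll TZ^3$. Apply Lemma \ref{smooth} to this box, with $Z^{40}$ in place of $Z$, and replace $\tau_1$ by $\tau_1+j\tau_2$. With \eqref{detA} and Lemma \ref{cusp} we get
\begin{equation}\label{nonadm}
\sum_{E\text{ not admissible}}(\#\Sel(E)-1)\ll X^{1+\ep}/Z .
\end{equation}
For each admissible $E$ we fix such $\tau_1,\tau_2,\fn$, and from now on we form $A,B$ with these $\tau_i$. Note that $N\fn\ll X^{1/4}Y^3$.

Call $\delta\neq1$ \emph{regular} if $(E,\delta)$ is balanced, so that $\|A\|,\|B\|\ll TY^3$, and if $A$ has no zero in $\IP^2(F)$ of height below $TY^{-34}$.

Let $\mathcal R(E)$ be the set of $r\in E^\times/E^{\times2}$ such that $r\fD=I_r^{-2}$ for an ideal $I_r$, and $N(r)\,\mathrm{disc}(E/F)$ is a square in $F$. By Hecke's theorem the class of $\fD$ is a square, so some $r$ satisfies the first condition. Multiplying it by $N(r)\,\mathrm{disc}(E/F)$ achieves the second. So $\mathcal R(E)$ is a coset of $\Sel(E)$. The form $\Tr(rxy)$ is unimodular on $I_r$, with square determinant. Call $r$ \emph{regular} if $\|rx^2\|\geq Y^{-C_4}$ for all non-zero $x\in I_r$.

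\begin{lemma}\label{regular}
Let $C_4$ be large in terms of $F$. Over all admissible $E$ together, there are $O(X^{1+\ep}/Z)$ irregular $\delta\neq1$ and $O(X^{1+\ep}/Z)$ irregular $r$.
\end{lemma}

\begin{proof}
The forms $A$ vanishing at a point of height $V$ make up an $\cO_F$-lattice of rank $5$ and covolume $\asymp V^2$. It has five independent elements with $\|A\|\ll V$. Summing over the points with $V<TY^{-34}$ gives $O((TY^3)^{11}TY^{-34})=O(X/Y)$ pairs $(A,B)$. With Lemma \ref{cusp} this proves the first claim.

For the second, attach to $E$ the form $f_E(y_1,y_2)=D\,N(y_1\tau_1+y_2\tau_2)$. Here $D$ is the discriminant of a suitable basis of a submodule of bounded index in $\cO_E$, so that $f_E$ is integral and $\|D\|\ll X$. Then $\|f_E\|\ll T_2:=X^{1/4}Y^3$.

If $r$ is irregular, some $\tau=rx^2\in\fD^{-1}$ has $0<\|\tau\|<Y^{-C_4}$. Its trace is integral and small, hence zero. Write $\tau=e(y_1\tau_1+y_2\tau_2)$, where $(y_1,y_2)$ are reduced coordinates of a point of height $V$. Then $e$ has bounded denominator, and
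$$\|e\|V\ll V_0:=X^{1/4}Y^{C-C_4}.$$
Taking norms shows that $ef_E(y_1,y_2)$ is a non-zero square. The form $f_E$ determines $E$, and it determines $(\tau_1,\tau_2)$ up to $F^\times$. Hence $f_E$ and $(y_1:y_2)$ determine $(E,r)$.

Restrict $V$ to a dyadic range, and do the same for the norm $V_1\ll V_0/V$ of the squarefree part of the ideal $(e)$. There are $O(V^2)$ points, and $O(V_1)$ square classes for $e$. Each class allows $O((T_2V^3/V_1)^{1/2})$ values of $f_E(y_1,y_2)$, and each value is taken by $O((T_2/V)^3)$ forms. The total is $O(X^\ep T_2^{7/2}V_0^{1/2})$, which is $O(X^{1+\ep}/Y)$ for large $C_4$.
\end{proof}

\subsection{From cubic extensions to Lagrangians}

Let $\Sel_0(E)\subset\Sel(E)$ consist of the classes which are squares at all infinite places and at all places above $2N_{E/F}(\tau_1\fD)$. It has index $O(X^\ep)$. Call $(E,r,r')$ a \emph{good triple} if $E$ is admissible, $r,r'\in\mathcal R(E)$ are regular, and $\delta=r'/r$ is a regular element of $\Sel_0(E)$.

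\begin{proposition}\label{triples}
There are $O(XY^C)$ good triples.
\end{proposition}

\begin{proof}
We attach to a good triple a lattice $W$, an element $g$ and a Lagrangian $L$.

\emph{The lattice.} The lattices $I_r$ and $I_{r'}$ are everywhere locally isometric. At odd primes both are unimodular with square determinant, and at the other places $\delta$ is a square. So both embed isometrically in the trace zero part of one quaternion algebra $\mathcal D$. Then $\cO=\cO_F\oplus I_r$ and $\cO'=\cO_F\oplus I_{r'}$ are orders, maximal at odd primes, and $\cO_\fp=b_\fp\cO'_\fp b_\fp^{-1}$ for some idele $(b_\fp)$ of $\mathcal D$. Define $W$ by $W_\fp=\cO_\fp b_\fp$. With the norm form, it is a lattice of the kind fixed in Section \ref{seckey}.

There are finitely many isometry classes of unimodular ternary lattices. So we may take $(\mathcal D,\cO,\cO',W)$ from a finite list depending only on $F$, with fixed majorants. Since $r$ is regular, reduction theory lets us choose the embedding of $I_r$ so that the majorant $\sum_\sigma|\sigma(rx^2)|$ is within a factor $O(Y^C)$ of the fixed one. We do the same for $r'$. Let $e_1,e_2,e_3$ be unit vectors on the three eigenlines of $E$ in $I_r\otimes\bar F$, and define $e_i'$ likewise. They have size $O(Y^C)$ in every embedding.

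The $E$-linear isometries $I_{r'}\otimes\bar F\to I_r\otimes\bar F$ are the multiplications by the eight square roots of $\delta$. Four of them have determinant $1$. These are conjugations, by elements of four lines in $\mathcal D\otimes\bar F$. If $b$ spans one line, then $e_1b,e_2b,e_3b$ span the others. So the lines are mutually orthogonal, and as a Galois set they are isomorphic to the set of common zeros of $A$ and $B$. They are the joint eigenlines of the maps $x\mapsto e_ix(e_i')^{-1}$, so the projections onto them have size $O(Y^C)$.

Let $K$ be the quartic algebra of $F$-linear endomorphisms of $\mathcal D$ which preserve each line. We claim that $W$ is stable under $\cO_K$, up to a bounded index above $2$. For odd $\fp$ we first pass to an unramified extension of $F_\fp$ over which $\delta$ is a square. For $\fp\mid2$ it is a square already. Then $b$ can be taken rational, and $b\cO_\fp'b^{-1}=\cO_\fp$. The algebra $K_\fp$ is $F_\fp\times E_\fp$, and its maximal order preserves $\cO_\fp b=(\cO_{F,\fp}\oplus I_{r,\fp})b$. The element $bb_\fp^{-1}$ normalizes $\cO_\fp$. So $\cO_\fp b$ is a scalar multiple of $W_\fp$ for odd $\fp$. For $\fp\mid2$ it is within bounded index of one, as the normalizer is compact modulo the centre. This proves the claim.

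\emph{The element $g$.} The conic $A=0$ has points wherever $\delta$ is a square. At all other places the form is unimodular on $\fa$, in odd residue characteristic. Hence the conic has a parametrization $\psi:F^2\to F^3$ by quadratic forms. Write $\det\psi$ for the determinant of its coefficients. Every parametrization over $F_v$ has the form
$$\psi_v(u)=c_v\psi(g_vu),\qquad\det\psi_v=(c_v\det g_v)^3\det\psi .$$

At a finite place, choose a basis $f_1,f_2,f_3$ of $\cO_v^3$ with $A(f_1,f_1)=A(f_1,f_2)=0$. Put $\alpha=A(f_2,f_2)$ and $\beta=A(f_1,f_3)$, so that $|\det A|_v=|\alpha\beta^2|_v$. Subtracting elements of $(2\beta)^{-1}\cO_vf_1$ from $f_2$ and $f_3$, we obtain vectors $f_2',f_3'$ in whose terms the form is $\alpha y^2+2\beta xz$. Take
$$\psi_v(u)=-\alpha u_1^2f_1+2\beta u_1u_2f_2'+2\beta u_2^2f_3'.$$
This is integral, with $|\det\psi_v|_v=|4\det A|_v$. At almost all places $\psi$ itself has these two properties, and there we take $\psi_v=\psi$. If $\fp\mid\fn$ then $\alpha$ is a uniformizer by \eqref{detA}, so $\varpi_\fp^{-1}\psi_\fp(t_\fp u)$ has the two properties as well.

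For the infinite places, note that $\|A\|\ll TY^3$ and $|N_{F/\IQ}\det A|\geq T^3/Y$. So we can choose $\psi_v$ such that its coefficient matrix and the inverse of that matrix are $O(Y^C)$.

This defines $g=(g_v)$. By the product formula, $\kappa=\prod_v|c_v\det g_v|_v$ satisfies $\kappa\gg T^{-1}Y^{-C}$. For $0\neq u\in F^2$ the zero $\psi(u)$ of $A$ has height $O(Y^C\lambda_g(u)^2/\kappa)$. Since $\delta$ is regular, we obtain the first of the two bounds
\begin{equation}\label{gbounds}
\lambda_g(u)\gg Y^{-C},\qquad|\det g|^{-2}\prod_v|f\circ g_v|_v\ll T^3Y^C .
\end{equation}
In the second, $f$ is the binary quartic form $B\circ\psi$, and $|\cdot|_v$ is applied to coefficients. It holds because its left side equals $\kappa^{-2}\prod_v|B\circ\psi_v|_v$. By the remark on $\fp\mid\fn$, both bounds also hold for $gt_\fd$, for every $\fd\mid\fn$.

\emph{The Lagrangian.} The roots $\xi_1,\dots,\xi_4\in\IP^1(\bar F)$ of $f$ correspond Galois-equivariantly to our four lines $l_1,\dots,l_4$. So
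$$L=\bigoplus_i\xi_i\otimes l_i$$
is a Lagrangian defined over $F$, and it is not null. Fix a basis $w_1,\dots,w_4$ of $\mathcal D$, and scale $x=x_L$ so that $x\wedge\bigwedge_i(u\otimes w_i)=f(u)$.

At a finite place, scale $\xi=(\xi_i)$ to a unimodular vector over $\cO_K\otimes\cO_v$. If $W_v$ is stable under $\cO_K$, then $\xi\otimes W_v$ is a direct summand of $\cO_v^2\otimes W_v$. Its Pl\"ucker vector is thus primitive. It corresponds to the form $N_{K/F}\det(\xi,u)$, which is primitive by Gauss's lemma, times a constant depending only on $W_v$ and the $w_i$. At infinite places we use the bound for the projections. We find that $|x|_v\leq C_v|f|_v$, where $\prod_vC_v\ll Y^C$ and the $C_v$ do not depend on the $\xi_i$. Apply this to $g_v^{-1}x$, which corresponds to $(\det g_v)^{-4}f\circ g_v$. By \eqref{gbounds},
$$H_{gt_\fd}(L)\ll X^{1/4}Y^C\qquad(\fd\mid\fn).$$

\emph{The count.} These bounds persist on $g\Omega$. Here $\Omega$ is the product of a fixed compact neighbourhood of $1$ at infinity and the stabilizer of all the lattices $t_\fd\widehat\cO_F^2$. The image of $g\Omega$ in $\PGL_2(F)\backslash\PGL_2(\IA_F)$ has measure $\gg Y^{-C}/N\fn$.

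The $\GL_2(F)$-orbit of $L$ determines the lines $l_i$. Their quotients $l_il_j^{-1}$ and $l_j^{-1}l_i$ are the lines through the $e_i$ and the $e'_i$, and these determine $(E,r,r')$ up to isomorphism. We apply Proposition \ref{mainprop} with $H=X^{1/4}Y^C$, and with $Y^C$ in place of $Y$. The number of good triples with given $W$ and $\fn$ is then
$$\ll Y^C\bigl(H^5N\fn^{-2}+H^3\bigr)\ll X^{3/4}Y^C .$$
There are $O(X^{1/4}Y^3)$ choices for $(W,\fn)$.
\end{proof}

\subsection{Proof of Theorem \ref{Thm2} for cubic extensions}\label{cubic}

There are $O(X^{1/2+\ep})$ Galois cubic extensions \cite{Wr}, and each has $h(E)\ll X^{1/2-1/(6m)+\ep}$ by \cite{BSTTTZ}. Their contribution is acceptable if $c\leq1/(3m)$. We turn to non-Galois $E$.

Let $0<\theta\leq1$, and let $E$ be admissible with $h(E)>X^\theta$. Then $\#\Sel_0(E)\geq8$ for large $X$. Suppose that the irregular $\delta\neq1$ make up at least a quarter of $\Sel_0(E)$, or that the irregular $r$ make up at least a quarter of $\mathcal R(E)$. By Lemma \ref{regular}, the sum of $h(E)$ over such $E$ is $O(X^{1+\ep}/Z)$.

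For the other $E$, at least an eighth of the pairs $(r,\delta)\in\mathcal R(E)\times\Sel_0(E)$ give good triples $(E,r,r\delta)$. Such an $E$ thus lies in $\gg h(E)X^{\theta-\ep}$ good triples. By \eqref{nonadm} and Proposition \ref{triples},
$$\sum_{h(E)>X^\theta}h(E)\ll_{\eta,\theta}X^{1+\ep}\bigl(Z^{-1}+Z^CX^{-\theta}\bigr).$$
We take $\eta=c\theta$, with $c$ small in terms of $F$. The sum is then $O_\theta(X^{1-c\theta+\ep})$.

We also have $\sum_Eh(E)\ll X^{1+\ep}$, by Lemma \ref{cusp} and because there are $O(X)$ cubic extensions \cite{DW}. Splitting the range of $h(E)$ at the points $X^{i\ep}$, for $i=1,2,\dots$, now gives $\sum_Eh(E)^{1+c}\ll X^{1+2\ep}$.

\subsection{Proof of Theorem \ref{Thm2} for quartic extensions}

Let $K/F$ be quartic with $D_K\leq X$. Let $S$ consist of the infinite places of $F$ and those dividing $2D_K$, and let $G_S$ be the Galois group of the maximal extension unramified outside $S$. Note that $C^{\#S}\ll X^\ep$.

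For an extension $k/F$ of bounded degree which is unramified outside $S$, let $M_k$ be the permutation module over $\IF_2$ on its $F$-embeddings. By Shapiro's lemma and class field theory,
$$h(k)\leq\#H^1(G_S,M_k)\ll h(k)X^\ep .$$

If the Galois group of $K/F$ is a $2$-group, all composition factors of $M_K$ are trivial, so $h(K)\ll X^\ep$. These $K$ are towers of two quadratic extensions. There are $O(X^\ep)$ of them for each discriminant, and so their contribution is acceptable.

Otherwise $K$ has a cubic resolvent field $E$. The relative discriminants of $K$ and $E$ differ by the square of an integral ideal $\mathfrak u$. We have $M_E=\IF_2\oplus V$ with $V$ of dimension $2$, and $M_K$ has composition factors $\IF_2,V,\IF_2$. Hence $h(K)\ll h(E)X^\ep$. The four embeddings of $K$ form a torsor under $V$. So at most $O(\#H^1(G_S,V))=O(h(E)X^\ep)$ fields $K$ belong to given $E$ and $\mathfrak u$. There are $O((X/D_E)^{1/2})$ possible ideals $\mathfrak u$. By the cubic case and dyadic summation,
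$$\sum_Kh(K)^c\ll X^{1+\ep}+X^\ep\sum_{D_E\leq X}h(E)^{1+c}(X/D_E)^{1/2}\ll X^{1+2\ep}.$$
This completes the proof of Theorem \ref{Thm2}, and with it that of Theorem \ref{Thm1}. \qed

\end{document}
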